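# The quantum query complexity of $k$-distinctness for growing $k$, and of min-entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-distinctness problem asks whether some symbol occurs at least $k$ times in a list of length $n$. Its quantum query complexity is known for fixed $k$, but already for $k=\log n$ no sublinear algorithm was known. We prove that the complexity is $\Theta(n^{3/4}k^{1/4})$ for $(\log\log n)^4\le k\le n/2$, and determine it up to polylogarithmic factors for all smaller $k$. This answers a question of Mande, Thaler and Zhu. We also show that estimating the min-entropy of a distribution on $d$ symbols to additive error $\varepsilon$ takes $\widetilde\Theta(d^{3/4}/\varepsilon)$ quantum queries, which closes a gap left by Li and Wu.

## 1. Introduction

For $x\in\Sigma^n$, let $C_c(x)=\{j:x_j=c\}$. The *frequency* of $c$ is $|C_c(x)|$, and $F_\infty(x)$ is the largest frequency. Let $Q(n,a,b)$ be the bounded-error quantum query complexity of distinguishing $F_\infty\ge b$ from $F_\infty\le a$, in the worst case over finite alphabets. The complexity of $k$-distinctness is $Q_k(n)=Q(n,k-1,k)$. Put
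$$e_k=\frac34-\frac1{4(2^k-1)}=1-\frac1{4-2^{2-k}} .$$
We write $\log$ for $\log_2$. All implied constants in our results are absolute.

### Previous results

**Fixed $k$.** Ambainis [3] gave an $O(n^{k/(k+1)})$-query algorithm, which is optimal for $k=2$ by Aaronson and Shi [1]. Belovs [6] improved this to $O_k(n^{e_k})$. After lower bounds by Bun, Kothari and Thaler [9] and by Mande, Thaler and Zhu [12], Belovs [7] proved the matching bound $\Omega_k(n^{e_k})$ in 2026. Ambainis, Kokainis and Vihrovs [4] then gave an elementary proof.

**Growing $k$.** Li and Wu [11] record the costs of the two algorithms as $O(k^2n^{k/(k+1)})$ and $O(2^{k^2}n^{e_k})$. Neither beats reading the whole list when $k=\log n$. Mande, Thaler and Zhu [12] showed that the approximate degree is $\widetilde O(n^{3/4})$ for polylogarithmic $k$. They asked for the quantum query complexity in this range, and in particular whether it is sublinear.

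**Maximum frequency and min-entropy.** Montanaro [13] related the approximation of $F_\infty$ to the gapped problem $Q(n,a,b)$ and observed that lower bounds for fixed $k$ transfer to it. For the min-entropy $H_\infty(p)=-\ln\max_cp_c$ on $d$ symbols, Li and Wu [11] proved a lower bound of $\Omega(\sqrt d/\varepsilon)$. They reduced the upper bound to $k$-distinctness with logarithmic $k$, which they left open. Maximum finding combined with amplitude estimation gives $\widetilde O(d/\varepsilon)$. The recent bound $\widetilde O(d^{1-1/\alpha}/\varepsilon)$ for Rényi entropy of fixed order $\alpha>2$ [15] also approaches linear in $d$ as $\alpha$ grows. Classically, Adibi and Krysta [2] showed that $\Theta(d\log d)$ samples are necessary and sufficient for small constant $\varepsilon$.

### New results

**Theorem 1 ($k$-distinctness).** Let $2\le k\le n/2$.

* (a) $Q_k(n)=O(n^{3/4}k^{1/4})$. In particular, the complexity is sublinear whenever $k=o(n)$.
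* (b) If $k\ge(\log\log n)^4$, then $Q_k(n)=\Theta(n^{3/4}k^{1/4})$.
* (c) For every $k$, $Q_k(n)$ equals $k^{1/4}n^{e_k}$ up to a factor $(\log n)^{O(1)}$.

**Theorem 2 (the gapped problem).** Put $\mathcal B=n^{3/4}b^{1/4}/(b-a)$.

* (a) For all real $0\le a<b\le n$, $Q(n,a,b)=O(\mathcal B)$.

For integers $1\le a<b\le n/4$, put $\Lambda=\log\log(n/b)$. The following hold over every alphabet with at least $2n/a$ symbols.

* (b) If $b/(b-a)\ge\Lambda^4$, then $\Omega(\mathcal B)$ queries are necessary.
* (c) If $a\ge\Lambda$ and $b\le16a$, then $\mathcal B/(\log(n/b))^{O(1)}$ queries are necessary.

For distributions there are two standard models. In the *list model* [8, 11], $p$ is the empirical distribution of a list that we can query. In the *purified model*, we can apply a unitary $U$ and its inverse, where $U|0\rangle=\sum_c\sqrt{p_c}\,|c\rangle|g_c\rangle$ for unknown unit vectors $g_c$. One list query implements such a $U$.

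**Theorem 3 (estimation).** Let $0<\varepsilon\le1$, and let $d$ and $n$ be sufficiently large.

* (a) In both models, $H_\infty(p)$ can be estimated to additive error $\varepsilon$ with $O(d^{3/4}/\varepsilon)$ queries. In both models (for a suitable list length), this is optimal up to a factor $(\log d)^{O(1)}$. It is optimal up to a constant factor if $\varepsilon\le\frac18(\log\log d)^{-4}$.
* (b) For lists of length $n$ and $\varepsilon\ge1/n$, $\ln F_\infty$ can be estimated to additive error $\varepsilon$ with $O(n^{3/4}\varepsilon^{-1/4})$ queries. This is optimal up to a factor $(\log n)^{O(1)}$, and up to a constant factor if $\varepsilon\le\frac18(\log\log n)^{-4}$.

These are query bounds. We make no claim about running time.

### Method

Our upper bound has a parallel in the classical work of Adibi and Krysta [2]. A fixed ratio between two frequencies becomes an *exponentially wide window* between the corresponding numbers of $r$-way collisions. They exploit this window, treating light and heavy symbols separately, to analyse collision counts whose order grows with the alphabet.

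We use collisions of all orders at once. An $r$-way collision gets weight $\kappa^{-r}$, where $\kappa$ lies inside the gap $(a,b)$. For a light symbol of frequency $m$, the series $\sum_r(m/\kappa)^r$ converges. For a symbol above the gap, the reciprocal series $\sum_r(\kappa/m)^r$ converges. A Gaussian kernel turns these two facts into a solution of the dual adversary program, with no exponential loss in $k$.

The lower bound builds on the recursion of Belovs [7] and the state differences of [4]. As in [2], the planted symbol is hidden under both hypotheses. The new step is to extrapolate the algorithm's state in the frequency of that symbol, using unevenly spaced nodes. This yields the factor $k^{1/4}$ and avoids any logarithmic loss.

## 2. Two tools

### The dual adversary norm

Let $X,Y\subseteq\Sigma^n$ be disjoint. For a real matrix $A$ on $X\times Y$, define
$$\operatorname{adv}(A)=\inf\Big(\max_{x\in X}\sum_j\|u_{xj}\|^2\cdot\max_{y\in Y}\sum_j\|v_{yj}\|^2\Big)^{1/2}.$$
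The infimum is over vectors in a real Hilbert space such that
$$A(x,y)=\sum_{j:\,x_j\ne y_j}\langle u_{xj},v_{yj}\rangle\qquad(x\in X,\ y\in Y).$$
It is finite because $X$ and $Y$ are disjoint. Let $J$ be the all-ones matrix, and let $\circ$ denote the entrywise product.

**Fact (Reichardt [14]; Lee, Mittal, Reichardt, Špalek and Szegedy [10]).** One can distinguish $X$ from $Y$ with bounded error using $O(\operatorname{adv}(J))$ quantum queries. The constant does not depend on $\Sigma$.

We use three standard properties.

* **(N1)** $\operatorname{adv}$ is a norm, so the triangle inequality holds for sums and integrals. To add two solutions, rescale each so that its two maxima are equal and take direct sums.
* **(N2)** If $X$ is partitioned into sets $X_i$, then $\operatorname{adv}(A)\le\sum_i\operatorname{adv}(A|_{X_i\times Y})$. This follows from (N1) by extending with zeros.
* **(N3)** If $E(x,y)=\langle\xi_x,\zeta_y\rangle$, then $\operatorname{adv}(A\circ E)\le\max_x\|\xi_x\|\cdot\max_y\|\zeta_y\|\cdot\operatorname{adv}(A)$. To see this, take tensor products.

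### A Gaussian lemma

**Lemma 4.** Let $\beta_x$ ($x\in X$) and $\alpha_y$ ($y\in Y$) be vectors in a real Hilbert space. For $\tau>0$, put $G_\tau(x,y)=\exp(-\tau\|\alpha_y-\beta_x\|^2/2)$. Then $G_\tau$ is a matrix of inner products of unit vectors. If
$$A(x,y)=\sum_{j:\,x_j\ne y_j}\big(s_{xj}+\langle f_{xj},\alpha_y-\beta_x\rangle\big)$$
for real numbers $s_{xj}$ and vectors $f_{xj}$, then
$$\operatorname{adv}(A\circ G_\tau)^2\le n\max_x\sum_j\big(s_{xj}^2+\|f_{xj}\|^2/\tau\big).$$
The same holds with the roles of $(x,\beta_x)$ and $(y,\alpha_y)$ exchanged.

*Proof.* The vectors involved span a finite-dimensional space. Let $\omega$ be a centred Gaussian vector in that space with covariance $\tau I$. Then
$$\mathbb E\,e^{i\langle\omega,z\rangle}=e^{-\tau\|z\|^2/2},\qquad
\mathbb E\,\langle f,\omega\rangle e^{i\langle\omega,z\rangle}=i\tau\langle f,z\rangle e^{-\tau\|z\|^2/2}.$$
Work with complex random variables and the real inner product $\operatorname{Re}\mathbb E[\bar uv]$. The first identity proves the first claim. For the second, take
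$$u_{xj}=\big(s_{xj}+i\langle f_{xj},\omega\rangle/\tau\big)e^{i\langle\omega,\beta_x\rangle},\qquad v_{yj}=e^{i\langle\omega,\alpha_y\rangle}.$$
Their inner product is $(s_{xj}+\langle f_{xj},\alpha_y-\beta_x\rangle)G_\tau(x,y)$. Their squared norms are $s_{xj}^2+\|f_{xj}\|^2/\tau$ and $1$. ∎

For a pair $(x,y)$ we write
$$n_c=|C_c(x)|,\qquad n'_c=|C_c(y)|,\qquad q_c=|C_c(x)\cap C_c(y)|.$$
Exactly $n_c-q_c$ positions satisfy $x_j=c\ne y_j$. Hence, for any numbers $z_c$,
$$\sum_c(n_c-q_c)z_c=\sum_{j:\,x_j\ne y_j}z_{x_j},\qquad
\sum_c(n'_c-q_c)z_c=\sum_{j:\,x_j\ne y_j}z_{y_j}.\tag{1}$$

## 3. The main upper bound

Fix $0<w<\kappa\le n$. In a given list, call a symbol *light* if its frequency is at most $\kappa-w$, and *heavy* otherwise. Call it a *witness* if its frequency is at least $\kappa+w$.

**Proposition 5.** Let $m\ge\kappa$. Suppose that every symbol is light in every $y\in Y$. Suppose that in every $x\in X$, at least $m$ positions carry witnesses and at most $256m$ positions carry heavy symbols. Then
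$$\operatorname{adv}(J)\le13B,\qquad\text{where } B=\frac{n^{3/4}\kappa^{1/2}}{w\,m^{1/4}}.$$

*Proof.* **Collision vectors.** For $C\subseteq[n]$ with $|C|<\kappa$, let $\mathbf 1_C\in\mathbb R^n$ be its indicator vector and put
$$\phi(C)=\bigoplus_{r\ge1}\kappa^{-r/2}\,\mathbf 1_C^{\otimes r}.$$
Then $\langle\phi(C),\phi(C')\rangle=h(|C\cap C'|)$, where
$$h(q)=\sum_{r\ge1}(q/\kappa)^r=\frac q{\kappa-q},\qquad h(p)-h(q)=(p-q)\,\frac{1+h(q)}{\kappa-p}.\tag{2}$$

Take one orthogonal copy of this space for each symbol $c$. In copy $c$, let $\alpha_y^c=\phi(C_c(y))$. Let $\beta_x^c=\phi(C_c(x))$ if $c$ is light in $x$, and $\beta_x^c=0$ otherwise. Put $\alpha_y=\sum_c\alpha_y^c$ and $\beta_x=\sum_c\beta_x^c$. From now on, "light", "heavy" and "witness" refer to $x$.

Let $D(x,y)=\|\alpha_y-\beta_x\|^2$, let $G_\tau$ be as in Lemma 4, and set
$$\lambda=\frac w{16\sqrt{mn}}\le\frac w\kappa .$$
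Entry by entry,
$$J=G_\lambda+\frac12\int_0^\lambda D\circ G_\tau\,d\tau.\tag{3}$$
We bound the two terms in turn.

**The term $G_\lambda$.** Let $m_x\ge m$ be the number of positions of $x$ that carry witnesses. For a witness $c$, define in copy $c$ the vector
$$g_{x,c}=\bigoplus_{r\ge1}(\sqrt\kappa/n_c)^r\,\mathbf 1_{C_c(x)}^{\otimes r}.$$
Its squared norm is $\sum_{r\ge1}(\kappa/n_c)^r=\kappa/(n_c-\kappa)\le\kappa/w$. Since $\beta_x^c=0$ and $q_c\le n'_c<n_c$,
$$1+\langle g_{x,c},\alpha_y-\beta_x\rangle=\sum_{r\ge0}(q_c/n_c)^r=\frac{n_c}{n_c-q_c}.$$
Therefore
$$1=\sum_{c\text{ witness}}(n_c-q_c)\,\frac{1+\langle g_{x,c},\alpha_y-\beta_x\rangle}{m_x}.$$
By (1), Lemma 4 applies to $A=J$. We take $s_{xj}=1/m_x$ and $f_{xj}=g_{x,x_j}/m_x$ at the witness positions, and zero elsewhere. This gives
$$\operatorname{adv}(G_\lambda)^2\le\frac nm\Big(1+\frac\kappa{w\lambda}\Big)\le\frac{2n\kappa}{mw\lambda}=32B^2.\tag{4}$$

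**The integral.** Write $D=\langle\beta_x,\beta_x-\alpha_y\rangle+\langle\alpha_y,\alpha_y-\beta_x\rangle$ and apply (2) in each copy. We obtain $D=D_1+D_2+E$, where
$$D_1=\sum_{c\text{ light}}(n_c-q_c)\frac{1+\langle\beta_x^c,\alpha_y\rangle}{\kappa-n_c},\qquad
D_2=\sum_{c}(n'_c-q_c)\frac{1+\langle\alpha_y^c,\beta_x\rangle}{\kappa-n'_c},\qquad
E=\sum_{c\text{ heavy}}\frac{q_c}{\kappa-n'_c}.$$
Indeed, a light symbol contributes $h(n_c)-h(q_c)$ to $D_1$ and $h(n'_c)-h(q_c)$ to $D_2$. A heavy symbol contributes $h(n'_c)$ to $D_2+E$.

By (1), $D_1$ has the form required in Lemma 4. At a position with light symbol $c=x_j$, take
$$s_{xj}=\frac{1+h(n_c)}{\kappa-n_c}\le\frac\kappa{w^2},\qquad f_{xj}=\frac{\beta_x^c}{\kappa-n_c},\qquad\text{so that }\|f_{xj}\|^2\le\frac\kappa{w^3}.$$
Take zero at the other positions. The matrix $D_2$ has the same form and the same bounds, with $x$ and $y$ exchanged. For $\tau\le\lambda\le w/\kappa$ we have $\kappa^2/w^4\le\kappa/(w^3\tau)$. Hence
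$$\operatorname{adv}(D_i\circ G_\tau)\le n\sqrt{2\kappa/(w^3\tau)}\qquad(i=1,2),$$
and so
$$\frac12\int_0^\lambda\operatorname{adv}\big((D_1+D_2)\circ G_\tau\big)\,d\tau\le2n\sqrt{2\kappa\lambda/w^3}=\frac B{\sqrt2}.\tag{5}$$

Finally, $E(x,y)=\langle\xi_x,\zeta_y\rangle$ for
$$\xi_x=\sum_{j:\,x_j\text{ heavy}}|j,x_j\rangle,\qquad\zeta_y=\sum_j\frac{|j,y_j\rangle}{\kappa-n'_{y_j}}.$$
Here $\|\xi_x\|\le16\sqrt m$ and $\|\zeta_y\|\le\sqrt n/w$, and the product of these bounds is $1/\lambda$. Applying (N3) twice gives $\operatorname{adv}(E\circ G_\tau)\le\operatorname{adv}(J)/\lambda$. Combining this with (3), (4) and (5),
$$\operatorname{adv}(J)\le4\sqrt2\,B+\frac B{\sqrt2}+\frac12\operatorname{adv}(J).$$
Since $\operatorname{adv}(J)$ is finite, it is at most $9\sqrt2\,B<13B$. ∎

**Proof of Theorem 2(a).** Let $X=\{F_\infty\ge b\}$, $Y=\{F_\infty\le a\}$ and $g=b-a$. For $i\ge0$, put $t_i=a+2^{-i}g$. Let $m_i(x)$ be the number of positions of $x$ whose symbol has frequency at least $t_i$.

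Define the *type* of $x\in X$ to be the least $i\ge0$ with $m_{i+1}(x)<256^{i+1}b$. It exists because $m_{i+1}(x)\le n$. By minimality, and because $m_0(x)\ge b$, a list of type $i$ satisfies $m_i(x)\ge256^ib$.

Apply Proposition 5 to the lists of type $i$, with
$$\kappa=\tfrac12(t_i+t_{i+1})\le b,\qquad w=2^{-i-2}g,\qquad m=256^ib.$$
Here $\kappa+w=t_i$ and $\kappa-w=t_{i+1}>a$, so its hypotheses hold. The resulting bound is at most
$$\frac{13\,n^{3/4}b^{1/2}}{2^{-i-2}g\cdot4^ib^{1/4}}=52\cdot2^{-i}\mathcal B.$$
By (N2), $\operatorname{adv}(J)\le104\,\mathcal B$, and the Fact completes the proof. ∎

## 4. An upper bound for small $k$

This section is needed only for Theorem 1(c). We show that Belovs's exponent is achievable with a constant that is singly exponential in $k$. The choice of the parameters $\lambda_r$ follows his algorithm [6].

**Proposition 6.** For $2\le k\le n$, $Q_k(n)\le2^{O(k)}n^{e_k}$.

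*Proof.* First take $X=\{k\le F_\infty\le2k\}$ and $Y=\{F_\infty<k\}$. For $r\ge1$ and a list $z$, put
$$\phi_r^c(z)=\sum_{T\subseteq C_c(z),\,|T|=r}|c,T\rangle,\qquad\phi_r(z)=\sum_c\phi_r^c(z),\qquad\Delta_r(x,y)=\|\phi_r(x)-\phi_r(y)\|^2.$$
Let $\sigma=n^{e_k-1}$ and $\lambda_r=\sigma^{2-2^{1-r}}$, so that $1=\lambda_0\ge\lambda_1\ge\cdots$. Define entrywise $G^{(r)}=\exp(-\frac12\sum_{i=1}^r\lambda_i\Delta_i)$, with $G^{(0)}=J$.

*Claim.* Let $1\le r\le k$ and $t\ge0$. Let $A(x,y)=\sum_c(n_c-q_c)H_{x,c}(q_c)$, where each $H_{x,c}$ is a polynomial of degree less than $r$ with $|H_{x,c}|\le4^k$ on $\{0,\dots,r-1\}$. Suppose that for each $x$, at most $N$ positions $j$ have $H_{x,x_j}\ne0$. Then
$$\operatorname{adv}\big(A\circ G^{(r-1)}\circ e^{-t\Delta_r/2}\big)\le2^{O(k)}\sqrt{nN/\lambda_{r-1}}.$$
The same holds with $x$ and $y$ exchanged.

To prove the claim, use Newton's formula to write $H_{x,c}(q)=\sum_{i<r}\eta_i\binom qi$ with $|\eta_i|\le2^i4^k$. We have $\langle\phi_i^c(x),\phi_i(y)\rangle=\binom{q_c}i$ and $\|\phi_i^c(x)\|^2=\binom{n_c}i\le4^k$. Apply Lemma 4 with $\tau=1$, assigning to each list $z$ the vector $\bigoplus_{1\le i<r}\sqrt{\lambda_i}\,\phi_i(z)\oplus\sqrt t\,\phi_r(z)$. For $c=x_j$, take
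$$s_{xj}=H_{x,c}(n_c),\qquad f_{xj}=\bigoplus_{1\le i<r}\eta_i\lambda_i^{-1/2}\phi_i^c(x)\oplus0.$$
Then $s_{xj}+\langle f_{xj},\alpha_y-\beta_x\rangle=H_{x,c}(q_c)$ and $s_{xj}^2+\|f_{xj}\|^2\le2^{O(k)}/\lambda_{r-1}$. The claim follows by (1).

For $1\le r<k$,
$$G^{(r-1)}-G^{(r)}=\frac12\int_0^{\lambda_r}\Delta_r\circ G^{(r-1)}\circ e^{-t\Delta_r/2}\,dt,$$
$$\Delta_r=\sum_c\Big[\binom{n_c}r-\binom{q_c}r\Big]+\sum_c\Big[\binom{n'_c}r-\binom{q_c}r\Big].$$
The first sum has the form in the claim. Take $H_{x,c}(q)=\big(\binom{n_c}r-\binom qr\big)/(n_c-q)$ if $n_c\ge r$, and $H_{x,c}=0$ otherwise. The second sum is symmetric. With $N=n$ we get
$$\operatorname{adv}(G^{(r-1)}-G^{(r)})\le2^{O(k)}n\lambda_r/\sqrt{\lambda_{r-1}}=2^{O(k)}n\sigma.$$

Next, for each $x$ choose one symbol $c$ with $n_c\ge k$. Let $H_{x,c}$ interpolate $1/(n_c-q)$ on $\{0,\dots,k-1\}$, and let the other polynomials be zero. Since $q_c<k$, this gives $A=J$. The claim with $r=k$, $t=0$ and $N=2k$ yields
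$$\operatorname{adv}(G^{(k-1)})\le2^{O(k)}\sqrt{n/\lambda_{k-1}}=2^{O(k)}n\sigma.$$
Summing, $\operatorname{adv}(J)\le2^{O(k)}n^{e_k}$.

It remains to remove the promise $F_\infty\le2k$. Pad with fresh symbols so that $n$ is a power of two. For each positive $x$, choose a minimal dyadic interval that contains $k$ equal symbols. Neither half does, so $x$ satisfies the promise on this interval.

Consider the lists $x$ whose chosen interval has length $\ell$. Let $x$ use the vectors of the length-$\ell$ solution on its interval and zero elsewhere. Let each $y$ use the vectors of that solution on all $n/\ell$ dyadic intervals. The cost is $\sqrt{n/\ell}\cdot2^{O(k)}\ell^{e_k}$. Since $e_k\ge2/3$, summing over powers of two $\ell\le n$ by (N2) gives $2^{O(k)}n^{e_k}$. ∎

## 5. The lower bound

Let $1\le a<b\le n/4$ be integers, and put $\theta=b/n$. Choose distinct integers $r_1,\dots,r_L\in[b-a,b]$, and note that $L\le b$. Define
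$$\nu_l=\prod_{i\ne l}\frac{r_i}{r_i-r_l},\qquad\mu_j=\sum_{l=1}^Ll\,|\nu_l|\,(r_l/b)^j.$$
By Lagrange interpolation,
$$\sum_l\nu_lP(r_l)=P(0)\quad\text{for every polynomial $P$ of degree less than $L$.}\tag{6}$$

**Proposition 7.** Suppose that $\gamma>0$ and $K\ge2$ satisfy $\mu_j\le\gamma^jK^{(j+1)^2}$ for $0\le j\le L$. Then, over any alphabet with at least $2n/a$ symbols, distinguishing $F_\infty\ge b$ from $F_\infty\le a$ requires
$$K^{-O(1)}\gamma^{-1}\theta^{-e_L}$$
queries.

*Proof.* By (6), $\mu_0\ge1$. Amplify a given algorithm to error at most $1/(16\mu_0^2)$. This multiplies its cost by $O(\log K)$. Let $T$ be the new number of queries, and defer all measurements to the end.

**The inputs.** Put $m_l=b-r_l\le a$ and $R_l=\lfloor n/(8bl^2)\rfloor$. Choose uniformly at random a family of disjoint *decoy* sets of positions, with $R_l$ sets of size $m_l$ for each $l$. They cover at most $n/4$ positions. Let $V$ be the set of remaining positions.

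Assign a fixed set of $1+\sum_lR_l$ symbols, by a uniformly random bijection, to the decoys and to one further *planted* class. Call all these choices the *background*.

For $S\subseteq V$, define a list $x^S$ as follows. Each decoy carries its symbol, $S$ carries the planted symbol, and every other position $i$ carries a filler symbol indexed by $\lceil i/a\rceil$. This uses at most $1+n/(4b)+\lceil n/a\rceil\le2n/a$ symbols. The list $x^S$ is negative if $|S|\le a$ and positive if $|S|=b$.

Let $O(S)$ be the oracle for $x^S$. The states of the algorithm satisfy $\psi_{t+1}(S)=U_{t+1}O(S)\psi_t(S)$, where $\psi_0$ and the unitaries $U_t$ do not depend on the input. Let $\Pi_C$ project onto query indices in $C$. It commutes with every oracle. With $D_i=O(\{i\})-O(\emptyset)$,
$$O(S)=O(\emptyset)+\sum_{i\in S}D_i,\qquad D_i=\Pi_{\{i\}}D_i\Pi_{\{i\}},\qquad\|D_i\|\le2.$$

**Extrapolated states.** Write $(r)_j=r(r-1)\cdots(r-j+1)$. For $0\le j\le L$ and $C\subseteq V$ with $|C|=b-j$, define
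$$\Phi_j^t(C)=\sum_{l:\,r_l\ge j}\nu_l\,\frac{(r_l)_j}{(b)_j}\ \mathop{\mathbb E}_{S\subseteq C,\ |S|=m_l}\psi_t(S).\tag{7}$$
The omitted terms have $(r_l)_j=0$. So (6) gives $\Phi_0^0=\psi_0$, and $\Phi_j^0=0$ for $1\le j<L$.

For $S\subseteq C$ we have $O(S)=O(C)-\sum_{i\in C\setminus S}D_i$. In the $l$-th term of (7), a given $i\in C$ lies outside $S$ with probability $(r_l-j)/(b-j)$. Conditionally on this, $S$ is a uniform subset of $C\setminus\{i\}$. Hence, for $j<L$,
$$\Phi_j^{t+1}(C)=U_{t+1}\big(O(C)\Phi_j^t(C)-W_j^t(C)\big),\qquad W_j^t(C)=\sum_{i\in C}D_i\,\Phi_{j+1}^t(C\setminus\{i\}).\tag{8}$$

Let $\|\cdot\|_2$ denote the root mean square norm over the background and a uniform $C\subseteq V$ of the appropriate size. Put $Z_j=\max_{t\le T}\|\Phi_j^t\|_2$. Since $(r_l)_j/(b)_j\le(r_l/b)^j$, we have $Z_L\le\mu_L$.

**Two estimates.** The summands of $W_j^t(C)$ are orthogonal. If $i$ is uniform in $C$, then $C'=C\setminus\{i\}$ is uniform. Given $C'$, the index $i$ is uniform in $V\setminus C'$, which has at least $n/2$ elements. Therefore
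$$\|W_j^t\|_2^2\le4\cdot\frac b{n/2}\,\|\Phi_{j+1}^t\|_2^2\le8\theta Z_{j+1}^2.\tag{9}$$

Next, let $S\subseteq C$ be distributed as in the $l$-th term of (7). The set $S$ and the $R_l$ decoys of the same size, together with their symbols, are exchangeable. Permuting them does not change the input list. Hence
$$\mathbb E\|\Pi_S\psi_t(S)\|^2\le\frac1{R_l+1}\le8l^2\theta.$$
Given the background and $S$, each position lies in $C\setminus S$ with probability at most $2\theta$. Thus
$$\mathbb E\|\Pi_C\psi_t(S)\|^2\le10\,l^2\theta.\tag{10}$$

**The recursion.** Let $1\le j<L$. Put $z=O(C)\Phi_j^t(C)$ and $z'=z-W_j^t(C)$. The vector $z'$ is the expression (7) with $O(S)\psi_t(S)$ in place of $\psi_t(S)$. By (10) and the triangle inequality, both $\|\Pi_Cz\|_2$ and $\|\Pi_Cz'\|_2$ are at most $\sqrt{10\theta}\,\mu_j$. Since $W_j^t=\Pi_CW_j^t$,
$$\|\Phi_j^{t+1}\|_2^2-\|\Phi_j^t\|_2^2=-\mathbb E\operatorname{Re}\langle W_j^t,\Pi_C(z+z')\rangle\le18\,\theta\mu_jZ_{j+1},$$
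where the last step uses Cauchy–Schwarz and (9). Summing over $t$ gives
$$Z_j^2\le18\,T\theta\mu_jZ_{j+1}.$$

Put $\tau=18T\theta\gamma$ and $\widetilde Z_j=Z_j/\gamma^j$. Then $\widetilde Z_j^2\le\tau K^{(j+1)^2}\widetilde Z_{j+1}$ for $1\le j<L$, and $\widetilde Z_L\le K^{(L+1)^2}$. Iterating, and using $\sum_{j\ge1}(j+1)^22^{-j}=11$, we get
$$Z_1\le\gamma K^{22}\,\tau^{1-2^{1-L}}.\tag{11}$$

**Conclusion.** Let $|C|=b$. The accepting component of $\psi_T(C)$ has norm at least $3/4$. The vector $\Phi_0^T(C)$ is a combination of final states on negative inputs, so its accepting component has norm at most $\mu_0\cdot\frac1{4\mu_0}=\frac14$. Hence $\|\psi_T-\Phi_0^T\|_2\ge1/2$.

On the other hand, $\psi_0=\Phi_0^0$, and by (8) each query increases $\|\psi_t-\Phi_0^t\|_2$ by at most $\|W_0^t\|_2$. By (9) and (11),
$$\frac12\le T\sqrt{8\theta}\,Z_1\le\frac{K^{22}}{6\sqrt\theta}\,\tau^{2-2^{1-L}}.$$
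It follows that $\tau\ge K^{-22}\theta^{1-e_L}$. Therefore $T\ge K^{-22}\theta^{-e_L}/(18\gamma)$. ∎

We now choose the nodes. Recall that $\Lambda=\log\log(1/\theta)\ge1$. If $L\ge\lfloor\Lambda\rfloor$, then $4(2^L-1)\ge\log(1/\theta)$, so
$$\theta^{-e_L}\ge\tfrac12\theta^{-3/4}.\tag{12}$$
Also, with $g=b-a$, we have $\mathcal B=(b/g)\theta^{-3/4}$.

**Proof of Theorem 2(b).** Take $L=\lfloor\Lambda\rfloor$ and $r_l=gl^4$. These nodes lie in $[g,b]$. We have
$$|\nu_l|=\prod_{i\ne l}\frac{i^2}{|i^2-l^2|}\cdot\prod_{i\ne l}\frac{i^2}{i^2+l^2}.$$
The first product equals $2(L!)^2/\big((L-l)!\,(L+l)!\big)\le2$. In the second, all factors are at most $1$, and those with $i<l$ are at most $1/2$. Hence $|\nu_l|\le4\cdot2^{-l}$.

Put $\gamma=g/b$. Using $l^s\le2^ss!\,e^{l/2}$,
$$\mu_j\le4\gamma^j\sum_{l\ge1}l^{4j+1}2^{-l}\le20\cdot2^{4j+1}(4j+1)!\,\gamma^j.$$
This is at most $\gamma^jK^{(j+1)^2}$ for an absolute constant $K$. Proposition 7 and (12) give the bound $\Omega(\mathcal B)$. ∎

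**Proof of Theorem 2(c).** By part (b), we may assume $b/g<\Lambda^4$. Take $L=\lfloor\Lambda\rfloor\le a$, $s=\lfloor a/L\rfloor\ge a/(2L)$ and $r_l=g+ls$. Then
$$\sum_l|\nu_l|\le\sum_l\frac{(b/s)^{L-1}}{(l-1)!\,(L-l)!}=\frac{(2b/s)^{L-1}}{(L-1)!}\le\frac{(64L)^{L-1}}{(L-1)!}\le(64e)^L.$$
So Proposition 7 applies with $\gamma=1$ and $K=2^{O(L)}$. By (12), it gives the bound $\theta^{-3/4}/(\log(1/\theta))^{O(1)}$. The remaining factor $b/g<\Lambda^4$ is absorbed into the logarithms. ∎

## 6. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Part (a) is Theorem 2(a) with $a=k-1$ and $b=k$.

Suppose $n/4<k\le n/2$. The $k$-threshold function on $n$ bits requires $\Omega(n)$ queries [5]. It reduces to $k$-distinctness by mapping every 1 to a common symbol and every 0 to a symbol specific to its position. So (b) and (c) hold in this range.

Now let $k\le n/4$. Part (b) follows from Theorem 2(b). If $k\ge1+\log\log n$, then $n^{e_k}=\Theta(n^{3/4})$, and (c) follows from Theorem 2(a) and 2(c).

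For smaller $k$, apply Proposition 7 with $L=k$ and $r_l=l$. Then $|\nu_l|=\binom kl$, so we may take $\gamma=1$ and $K=k2^k$. This gives $Q_k(n)\ge2^{-O(k)}n^{e_k}$. Together with Proposition 6 this proves (c), because $2^{O(k)}=(\log n)^{O(1)}$ here. ∎

**Lemma 8.** Suppose it is known that $F_\infty\ge F_0\ge1$. Then $\ln F_\infty$ can be estimated to additive error $\varepsilon\le1$, with probability at least $9/10$, using
$$O\big(\min\{(n/F_0)^{3/4}/\varepsilon,\ n^{3/4}\varepsilon^{-1/4}\}\big)$$
queries.

*Proof.* Consider the test of Theorem 2(a) on an arbitrary list. Unless the test errs, the answer "large" implies $F_\infty>a$ and the answer "small" implies $F_\infty<b$.

For each $i\ge0$ with $2^{i+1}F_0\le n$, run the test with $(a,b)=(2^iF_0,2^{i+1}F_0)$ and error $2^{-i}/50$. The total cost is
$$O\Big(\sum_i(i+1)\big(n/(2^iF_0)\big)^{3/4}\Big)=O\big((n/F_0)^{3/4}\big).$$
Let $i$ be the first index whose test answers "small" or was not run. Put $u=\max\{F_0,2^{i-1}F_0\}$. Then $F_\infty\in[u,\min\{4u,n\}]$.

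Given an interval $[\ell,\ell+3w]$ containing $F_\infty$, the test with $(a,b)=(\ell+w,\ell+2w)$ discards one third of it. This costs $O(n^{3/4}u^{1/4}/w)$ queries. Repeat until the length is below $\max\{\varepsilon u,1\}$, giving the $i$-th test from the end error $2^{-i}/50$. The final interval determines $F_\infty$ either exactly or within a factor $1+\varepsilon$.

The gaps shrink geometrically, so this stage costs $O\big(n^{3/4}u^{1/4}/\max\{\varepsilon u,1\}\big)$. Both stated bounds follow, since $u\ge F_0$ and $\max\{\varepsilon u,1\}\ge(\varepsilon u)^{1/4}$. The total error is at most $4/50$. ∎

**Proof of Theorem 3(a).** *Upper bound.* We show more generally that $O(\rho^{-3/4}/\varepsilon)$ purified queries suffice when $\max_cp_c\ge\rho$ is known. One can always take $\rho=1/d$.

Adibi and Krysta [2, Corollary 4.2] prove the following. If $x$ consists of $n\ge48\eta^{-2}\rho^{-1}\ln(23/(\delta\rho))$ independent samples from $p$, where $0<\eta\le1$, then $-\ln(F_\infty(x)/n)$ is within $\eta$ of $H_\infty(p)$ with probability at least $1-\delta$.

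Take $\eta=\varepsilon/2$ and $\delta=1/10$. On this event, $F_\infty(x)\ge n\rho/2$. Lemma 8, with $F_0=n\rho/2$ and accuracy $\varepsilon/2$, then estimates $H_\infty(p)$ using $O(\rho^{-3/4}/\varepsilon)$ queries to $x$. The overall success probability is at least $4/5$.

We simulate queries to $x$ by the purification underlying compressed oracles [16]. Keep $n$ registers, each initially $|0\rangle$. Controlled on the query index $j$, swap register $j$ into a work location. Apply $U$, add the resulting symbol to the answer register, apply $U^{-1}$, and swap back.

This operation equals $(U^{\otimes n})^{-1}\widehat O\,U^{\otimes n}$, where $\widehat O$ queries the list of symbols held in the registers. The factors $U^{\otimes n}$ commute with the algorithm's other gates, so they cancel between queries. The first one prepares a purification of $n$ independent samples, and the last inverse does not affect the output. The simulation is therefore exact and costs two purified queries per list query.

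*Lower bound.* It suffices to treat the list model. Let
$$a=\lceil\max\{1/\varepsilon,\log\log d\}\rceil,\qquad b=\lfloor e^{2\varepsilon}a\rfloor+1,\qquad n=\lfloor ad/2\rfloor.$$
Since $\ln(b/a)>2\varepsilon$, an estimator distinguishes $F_\infty\ge b$ from $F_\infty\le a$. We have $2n/a\le d$ and $b-a\le8\varepsilon a$, so $b\le9a$. Also $n/b=\Theta(d)$ and $\Lambda\le\log\log d\le a$. Hence $\mathcal B=\Omega(d^{3/4}/\varepsilon)$. Theorem 2(c) applies for every $\varepsilon\le1$, and Theorem 2(b) applies when $\varepsilon\le\frac18(\log\log d)^{-4}$. ∎

**Proof of Theorem 3(b).** The upper bound is Lemma 8 with $F_0=1$.

If $\varepsilon\le\frac18(\log\log n)^{-4}$, put $k=\lfloor1/(2\varepsilon)\rfloor$. Then $(\log\log n)^4\le k\le n/2$ and $\ln\frac k{k-1}>2\varepsilon$. So an estimator solves $k$-distinctness, and Theorem 1(b) gives the bound $\Omega(n^{3/4}\varepsilon^{-1/4})$.

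For larger $\varepsilon\le1$, an estimator distinguishes $F_\infty\ge8a$ from $F_\infty\le a$, where $a=\lceil\log\log n\rceil$. Theorem 2(c) then gives the bound $n^{3/4}/(\log n)^{O(1)}$. This suffices because $\varepsilon^{-1/4}=O(\log\log n)$. ∎

## References

1. S. Aaronson and Y. Shi. Quantum lower bounds for the collision and the element distinctness problems. *J. ACM* 51, 2004.
2. A. Adibi and P. Krysta. Tight sample bounds for Rényi and min-entropy estimation. arXiv:2607.16966, 2026.
3. A. Ambainis. Quantum walk algorithm for element distinctness. *SIAM J. Comput.* 37, 2007.
4. A. Ambainis, M. Kokainis and J. Vihrovs. Elementary proofs of quantum lower bounds for element distinctness, $k$-sum and $k$-distinctness. arXiv:2610.32693, 2026.
5. R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM* 48, 2001.
6. A. Belovs. Learning-graph-based quantum algorithm for $k$-distinctness. *FOCS*, 2012.
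7. A. Belovs. Tight quantum lower bound for $k$-distinctness. arXiv:2604.05133, 2026.
8. S. Bravyi, A. Harrow and A. Hassidim. Quantum algorithms for testing properties of distributions. *IEEE Trans. Inf. Theory* 57, 2011.
9. M. Bun, R. Kothari and J. Thaler. The polynomial method strikes back: tight quantum query bounds via dual polynomials. *Theory of Computing* 16, 2020.
10. T. Lee, R. Mittal, B. Reichardt, R. Špalek and M. Szegedy. Quantum query complexity of state conversion. *FOCS*, 2011.
11. T. Li and X. Wu. Quantum query complexity of entropy estimation. *IEEE Trans. Inf. Theory* 65, 2019. arXiv:1710.06025.
12. N. Mande, J. Thaler and S. Zhu. Improved approximate degree bounds for $k$-distinctness. *TQC*, 2020. arXiv:2002.08389.
13. A. Montanaro. The quantum complexity of approximating the frequency moments. *Quantum Inf. Comput.* 16, 2016. arXiv:1505.00113.
14. B. Reichardt. Reflections for quantum query algorithms. *SODA*, 2011.
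15. Z. Xiong, C. Gao and L. Li. Towards quantum query-optimal Rényi entropy estimation. arXiv:2610.19936, 2026.
16. M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. *CRYPTO*, 2019.
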